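\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\newtheorem*{propA}{Property A}
\newtheorem*{assO}{Assumption $\Omega$}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\ee}{\mathbf e}
\newcommand{\bD}{\mathbf D}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\jx}{\langle \xi\rangle}
\DeclareMathOperator*{\esssup}{ess\,sup}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Plane flow past a thin cylinder]{On the Existence, Drag and Far Field of Plane Boltzmann Flows past a Thin Cylinder}
\author{Claude}
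\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we consider a stationary stream of hard sphere gas across an infinite convex cylinder. Assuming that the cross section is small compared with the mean free path, we construct a nonnegative solution of the Boltzmann equation for every Mach number other than $0$ and $1$, with arbitrary wall temperature and accommodation coefficient. We prove the $\mathrm{Kn}^{-1}\log \mathrm{Kn}$ law for the correction to the free molecular drag. We also identify the far field, which is Gaussian along the wake and a viscous Burgers wave along each Mach line.
\end{abstract}

\maketitle

\section{Introduction}

A rarefied gas flowing steadily across an infinite cylinder $\cO\times\R$ is governed by the Boltzmann equation
\begin{equation}\label{BE}
v\cdot\nabla_xF=Q(F,F),\quad (x,v)\in\Omega\times\R^3,\quad \Omega:=\R^2\setminus\cO.
\end{equation}
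The position has two components, while the velocity $v=(\bar v,v_3)$ has three. We identify $\R^2$ with $\R^2\times\{0\}$. For hard spheres, $Q(f,g):=Q^+(f,g)-f\,\nu[g]$, where
\begin{gather*}
Q^+(f,g):=\frac12\int_{\R^3}\int_{\mathbb S^2}|v-v_*|f(v')g(v_*')\,d\sigma dv_*,\quad
\nu[g]:=2\pi\int_{\R^3}|v-v_*|g(v_*)\,dv_*,\\
v':=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\quad v_*':=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\end{gather*}
Note that $Q^+$ is symmetric. At infinity we prescribe a uniform stream,
\begin{equation}\label{inf}
F(x,v)\to M(v):=\pi^{-\frac32}e^{-|v-U|^2}\quad\text{as }|x|\to\infty,
\end{equation}
with $U\in\R^2$. Its speed of sound is $c_s:=\sqrt{5/6}$.

Let $n$ be the unit normal of $\partial\cO$ pointing into $\cO$, and let $\Gamma^\pm:=\{(x,v)\in\partial\cO\times\R^3\mid \pm n\cdot v>0\}$. On $\Gamma^-$ we impose the Maxwell condition
\begin{equation}\label{BC}
F=\cR F:=(1-\alpha)F(x,v-2(n\cdot v)n)+\alpha M_w\int_{n\cdot u>0}F(x,u)\,n\cdot u\,du,
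\end{equation}
where $M_w:=2\pi^{-1}T^{-2}e^{-|v|^2/T}$. The accommodation coefficient $\alpha:\partial\cO\to[0,1]$ and the wall temperature $T:\partial\cO\to[T_-,T_+]\subset(0,\infty)$ are arbitrary measurable functions.

The flow past an obstacle is one of the classical problems of kinetic theory. Ukai and Asano proved existence and stability for small $|U|$ in space dimension at least three \cite{UA1,UA2}. Esposito, Guo and Marra treated three dimensional flows at small Mach and Knudsen numbers \cite{EGM}. Maslova studied stationary problems at large Knudsen numbers \cite{Mas77} and in unbounded domains \cite{Mas81}. For bounded domains, solutions near a Maxwellian were constructed in \cite{EGKM}. Chen, Hsia, Kawagoe and Su obtained solutions with weighted gradient bounds in small convex domains \cite{CHKS}, and the smallness of the domain was removed in \cite{CHK}. We know of no existence theorem in the literature for the plane problem \eqref{BE}--\eqref{BC} with a supersonic stream.

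The plane problem has two difficulties that are absent in three dimensions. First, the wake and the Mach waves have height $|x|^{-1/2}$ and width $|x|^{1/2}$, so along the Mach lines the nonlinearity is as strong as the dissipation at every distance. For the incompressible Navier--Stokes equations, the plane problem at small Reynolds number was solved by Finn and Smith \cite{FS}. Second, the expansion around the free molecular flow diverges at its first step. Formal arguments predict that the drag has a correction of relative order $\mathrm{Kn}^{-1}\log\mathrm{Kn}$, where $\mathrm{Kn}$ is the Knudsen number; see \cite{SLKD} and the references there.

In this article, we solve the plane problem for thin cylinders, prove the logarithmic law, and determine the far field.

We now describe the setting. We write $\jv:=1+|v|$ and fix $0<\beta<\min\{1,1/T_+\}$. The constants implied by $\lesssim$ and $O(\cdot)$ depend only on $U$, $T_\pm$ and $\beta$. Pointwise statements hold almost everywhere. The linearized operator $Lf:=Q(M,f)+Q(f,M)$ has the following classical properties \cite[Chapter 7]{CIP}.

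\begin{propA}
We have $L=-\nu+K$, where $\nu:=\nu[M]$ is comparable to $\jv$, and $Kf=2Q^+(f,M)-M\nu[f]$ has the kernel $k=k^+-k^-$,
\[
k^+(v,u)=\frac{4}{\sqrt\pi\,|u-v|}\exp\left(-\frac{((v-U)\cdot(u-v))^2}{|u-v|^2}\right),\quad k^-(v,u)=2\pi|u-v|M(v).
\]
The operator $K$ is compact and self-adjoint on $H:=L^2(dv/M)$. The null space of $L$ is spanned by $M$, $v_iM$ and $|v|^2M$. If $P$ is the orthogonal projection onto it, then $-(Lf,f)_H\gtrsim\|f-Pf\|_H^2$.
\end{propA}

\begin{assO}
The set $\cO\subset\R^2$ is compact and convex, has nonempty interior, contains the origin, and has diameter at most $\eps\le1$.
\end{assO}

Thus $\eps$ plays the role of $\mathrm{Kn}^{-1}$. We introduce
\begin{align*}
&\tau(x,v):=\inf\{s>0\mid x-s\bar v\in\cO\},\quad \Sigma:=\{\tau<\infty\},\quad q(x,v):=x-\tau\bar v,\\
&m(v):=e^{-\beta|v|^2},\quad z(v):=\jv/|\bar v|,\quad \omega:=z^{\frac23}m,\quad H_m:=L^2(dv/m),\\
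&\|f\|_p:=\esssup_v\frac{\|f(\cdot,v)\|_{L^p(\R^2)}}{\omega(v)},\quad
\|f\|_{p,w}:=\esssup_v\frac{\|f(\cdot,v)\|_{L^{p,\infty}(\R^2)}}{\omega(v)}.
\end{align*}
The Banach spaces $Y\subset Z\subset X$ are defined by the norms
\[
\|f\|_Y:=\|f\|_1+\|f\|_\infty,\quad \|f\|_Z:=\|f\|_{\frac32,w}+\|f\|_\infty,\quad \|f\|_X:=\|f\|_{3,w}+\|f\|_\infty.
\]
Our reference state is the attenuated free molecular flow
\[
F_0:=M+b,\quad b(x,v):=\one_\Sigma\, e^{-\nu\tau}(\cR M-M)(q,v).
\]
The functions $b$, $F-M$ and $F-F_0$ are extended by zero to $\cO$. A solution is a function $F$ with $F-M\in X$ which satisfies \eqref{BE} in distributions and whose traces satisfy \eqref{BC}. The traces exist because $F$ is absolutely continuous along almost every line.

Our first result is the following.

\begin{theorem}\label{thm:exist}
Let $|U|\notin\{0,c_s\}$. There are $\delta,\eps_0>0$, depending only on $U$, $T_\pm$ and $\beta$, such that the following holds under \textbf{Assumption $\Omega$} with $\eps<\eps_0$. The problem \eqref{BE}--\eqref{BC} has exactly one solution with $\|F-F_0\|_X\le\delta$. It satisfies
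\[
0\le F\lesssim m,\quad \|F-F_0\|_X\lesssim\eps^{\frac23},
\]
and the convergence \eqref{inf} is uniform in $v$.
\end{theorem}

Let $d\ell$ denote arc length. The force per unit length on the cylinder is
\[
\bD:=\int_{\partial\cO}\int_{\R^3}\bar v\,(n\cdot v)F\,dvd\ell=\int_{\Gamma^+}\Psi F\,n\cdot v\,dvd\ell,
\]
where, by \eqref{BC}, $\Psi(x,v):=2(1-\alpha)(n\cdot v)n+\alpha(\bar v+\frac12\sqrt{\pi T}\,n)$. For $\ee\in\mathbb S^1$, let $\Pi_\ee$ be the half-plane $\{(r\ee,u_3)\mid r>0\}$ with its area measure. We put
\begin{gather*}
\bar\Psi(v):=\int_{\partial\cO}(n\cdot v)_+\Psi\,d\ell,\quad \bar B(u):=\int_{\partial\cO}(n\cdot u)_-(\cR M-M)\,d\ell,\\
\bD_0:=\int_{\R^3}\bar\Psi M\,dv,\quad
\bD_1:=\int_{\mathbb S^1}\int_{\Pi_\ee}\int_{\Pi_{-\ee}}\bar\Psi(v)k(v,u)\bar B(u)\,dvdud\ee .
\end{gather*}
Here $\bD_0$ is the free molecular force. Under dilations of the cylinder, $\bD_0$ is homogeneous of degree one and $\bD_1$ of degree two.

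\begin{theorem}\label{thm:drag}
The solution of Theorem \ref{thm:exist} satisfies
\[
\bD=\bD_0+\bD_1\log\frac1\eps+O(\eps^2).
\]
If $\cO$ is a disc, $\alpha=1$ and $T$ is constant, then $\bD_1\cdot U<0$ for all large $|U|$.
\end{theorem}

To describe the far field, let $(\ee,\theta)$ be an orthonormal pair in $\R^2$ and let $c:=v-U$. We define
\begin{gather*}
\chi_1:=\sqrt2\,c\cdot\ee,\quad \chi_2:=\sqrt2\,c_3,\quad \chi_3:=\sqrt{\tfrac25}\left(|c|^2-\tfrac52\right),\quad \chi_\pm:=\pm c\cdot\theta+\tfrac25c_s|c|^2,\\
h_\lambda(t,y,v):=\lambda\,(F-M)(\lambda^2t\,\ee+\lambda y\,\theta,v),\quad
\mathfrak m_i:=-\int_{\partial\cO}\int_{\R^3}\chi_i\,(n\cdot v)F\,dvd\ell .
\end{gather*}
When $U\cdot\ee>0$ and $P((v\cdot\theta)\chi_iM)=0$, we solve $L(\zeta_iM)=(v\cdot\theta)\chi_iM$ with $P(\zeta_iM)=0$ and set
\[
\kappa_i:=-\int_{\R^3}\zeta_i(v\cdot\theta)\chi_iM\,dv>0,\quad
\cG_i(t,y):=\one_{t>0}\left(\frac{U\cdot\ee}{4\pi\kappa_it}\right)^{\frac12}e^{-\frac{(U\cdot\ee)y^2}{4\kappa_it}}.
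\]

\begin{theorem}\label{thm:far}
For the solution of Theorem \ref{thm:exist}, with $\eps_0$ decreased if necessary, $h_\lambda$ converges in $L^2_{\rm loc}(\R^2;H_m)$ as $\lambda\to\infty$. The limit $h_\infty$ is as follows.
\begin{enumerate}
\item If $U\cdot\theta\notin\{0,\pm c_s\}$, then $h_\infty=0$.
\item (Wake.) If $\ee=U/|U|$, then $h_\infty=|U|^{-1}\sum_{i=1}^3\mathfrak m_i\cG_i\chi_iM$.
\item (Mach lines.) If $U\cdot\theta=-c_s$ and $U\cdot\ee>0$, then $h_\infty=w\chi_+M$, where
\begin{equation}\label{HC}
w=-3\kappa_+\partial_y\log\left(1+\left(e^{\frac{\mathfrak m_+}{3\kappa_+U\cdot\ee}}-1\right)\int_y^\infty\cG_+(t,y')\,dy'\right)
\end{equation}
is the source solution of the Burgers equation
\begin{equation}\label{Burgers}
(U\cdot\ee)\,\partial_tw+\tfrac13\partial_y(w^2)-\kappa_+\partial_y^2w=\mathfrak m_+\delta_{(0,0)}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
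The Burgers waves do occur. For a specularly reflecting disc of diameter $\eps$, the fluxes of mass and energy through the wall vanish, so $\mathfrak m_+=(\frac45c_sU-\theta)\cdot\bD$. Here $\bD_0$ is a positive multiple of $U$ of order $\eps$, so $\mathfrak m_+>0$ for small $\eps$ by Theorem \ref{thm:drag}. Since $\|F-M\|_3<\infty$ would imply $h_\infty=0$, the weak space in $X$ cannot be replaced by $L^3$.
\end{remark}

\begin{remark}
We do not treat the cases $U=0$ and $|U|=c_s$, where Lemma \ref{lem:rect} fails, nor the stability of the flow in time.
\end{remark}

Our proof starts from the equation for $\phi:=F-F_0$. Let $S_\Omega A$ be the solution of
\[
v\cdot\nabla_x\phi+\nu[F_0]\phi=A\ \text{ in }\Omega\times\R^3,\quad \phi=\cR\phi\ \text{ on }\Gamma^-,
\]
extended by zero to $\cO$. Since $v\cdot\nabla_xF_0=-\nu b$ and $F_0$ satisfies \eqref{BC}, the problem is equivalent to
\begin{equation}\label{IE}
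\phi=S_\Omega\left(K_0\phi+E+Q(\phi,\phi)\right),
\end{equation}
where $K_0\phi:=2Q^+(\phi,F_0)-F_0\nu[\phi]$ and $E:=Kb+Q(b,b)$. We compare \eqref{IE} with the problem in the whole plane by means of
\[
SA(x,v):=\int_0^\infty e^{-\nu s}A(x-s\bar v,v)\,ds,\quad \cD:=S_\Omega K_0-SK.
\]
The operator $\cD$ is not small, but its square is.

\begin{lemma}\label{lem:D}
Under \textbf{Assumption $\Omega$}, we have
\[
\|\cD\phi\|_Y\lesssim\|\phi\|_\infty,\quad \|SK\cD\phi\|_Y+\|\cD^2\phi\|_Y\lesssim\eps^{\frac12}\|\phi\|_\infty.
\]
\end{lemma}

The mechanism behind this lemma is taken from \cite{CHKS}. There, an integration in velocity turns a kinetic singularity into the inverse square root of a distance, whose integral along a line is small in a small domain. The factor $|v|^{-1}$ produced by the line integral is absorbed by the next collision. Here the small set is the obstacle, and the distance is $|x|$.

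We call $A$ microscopic if $\int A\,(1,v,|v|^2)\,dv=0$ for all $x$. Lemma \ref{lem:D} leads to the following linear result.

\begin{lemma}\label{lem:lin}
Let $|U|\notin\{0,c_s\}$ and let $\eps$ be small. Suppose that $\|A_1/\jv\|_\infty<\infty$, $S_\Omega A_1\in Y$, and that $A_2$ is microscopic with $A_2/\jv\in Z$. Then $\phi=S_\Omega(K_0\phi+A_1+A_2)$ has a unique solution in $X$, and
\[
\|\phi\|_X\lesssim\|S_\Omega A_1\|_Y+\|A_2/\jv\|_Z.
\]
\end{lemma}

The nonlinear term fits this estimate with no room in the exponents.

\begin{lemma}\label{lem:bil}
We have $\|Q(\phi,\psi)/\jv\|_{\frac32,w}\lesssim\|\phi\|_{3,w}\|\psi\|_{3,w}$ and $\|Q(\phi,\psi)/\jv\|_\infty\lesssim\|\phi\|_\infty\|\psi\|_\infty$. Moreover, $Q(\phi,\psi)+Q(\psi,\phi)$ is microscopic.
\end{lemma}

Several other ingredients have known origins. The Fourier analysis of the linearized equation goes back to \cite{EP,UA1}, and the change of Gaussian weight to \cite{Caf}. Weak Lebesgue spaces were used for critical exterior problems in \cite{KY}. Theorem \ref{thm:far} is proved by the moment method of \cite{BGL}. The profile \eqref{HC} is the diffusion wave familiar from viscous conservation laws \cite{Kaw}.

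Section \ref{sec:pre} collects estimates for the collision operator and the geometry. The linear theory is developed in Section \ref{sec:lin}, and Theorem \ref{thm:exist} is proved in Section \ref{sec:nonlin}. Sections \ref{sec:drag} and \ref{sec:far} deal with the drag and the far field. The sign of $\bD_1$ is computed in the appendix.

\section{Preliminary estimates}\label{sec:pre}

We norm $L^{p,\infty}$, $1<p<\infty$, by $\sup_I|I|^{1/p-1}\int_I|f|$, where $I$ ranges over sets of finite positive measure. We use the following standard facts \cite{Hunt,ONeil}. The product maps $L^{3,\infty}\times L^{3,\infty}$ boundedly to $L^{3/2,\infty}$. The convolution maps $L^{3/2,\infty}\times L^{3/2,\infty}$ boundedly to $L^{3,\infty}$. The Fourier transform maps $L^{3/2,\infty}$ boundedly to $L^{3,\infty}$. Finally, $\|f\|_{L^r(I)}\le C_{p,r}|I|^{1/r-1/p}\|f\|_{L^{p,\infty}}$ for $r<p$.

\subsection{Estimates for the linearized operator}

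Let $k^\sharp:=k^++k^-$.

\begin{lemma}\label{lem:k}
For every $0<\beta'<1$, with constants depending on $\beta'$,
\[
\left(k^\sharp(v,u)+\jv^{-2}|u-v|\,|\nabla_{u,v}k(v,u)|\right)e^{-\beta'|u|^2}\lesssim e^{-\beta'|v|^2}\,\frac{e^{-c|u-v|^2}}{|u-v|}.
\]
\end{lemma}

\begin{proof}
Let $r=|u-v|$, $p=v\cdot(u-v)/r$ and $\beta'<\beta''<1$. Then $|u|^2-|v|^2=(p+r)^2-p^2$ and $k^+\lesssim r^{-1}e^{-\beta''p^2}$. Hence
\[
k^+e^{\beta'(|v|^2-|u|^2)}\lesssim r^{-1}e^{-(\beta''-\beta')p^2-\beta'(p+r)^2}\le r^{-1}e^{-2cr^2}.
\]
Similarly, $k^-e^{\beta'(|v|^2-|u|^2)}\lesssim re^{-(\beta''-\beta')|v|^2-\beta'|u|^2}\lesssim r^{-1}e^{-2cr^2}$. Direct differentiation gives $r|\nabla k|\lesssim\jv^2(1+r)k^\sharp$.
\end{proof}

The functions $|\bar u|^{-2/3}$ and $|u-v|^{-1}$ are locally square integrable. Thus Lemma \ref{lem:k} with $\beta'=\beta$ and $\beta'=\beta/2$ gives, by the Cauchy--Schwarz inequality,
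\begin{equation}\label{Kw}
\int k^\sharp(v,u)\langle u\rangle^j\omega(u)\,du\lesssim\jv^{j+\frac23}m\quad(0\le j\le1),\qquad |Kf|\lesssim m^{\frac12}\|f\|_{H_m}.
\end{equation}
By Young's inequality, $K$ is also bounded on $H_m$. For functions of $v$ we write $|f|_\omega:=\esssup|f|/\omega$. Note that $\|f\|_{H_m}\lesssim\min\{\|f\|_H,|f|_\omega\}$.

For $\xi\in\R^2$, let $S_\xi:=(\nu+iv\cdot\xi)^{-1}$. By \eqref{Kw}, $|S_\xi Kf|\lesssim|f|_\omega\,m\,(1+|v\cdot\xi|)^{-1/3}$. Since $\int e^{-c|u-v|^2}(1+|u\cdot\xi|)^{-2/3}du\lesssim\jx^{-2/3}$, Lemma \ref{lem:k} and the Cauchy--Schwarz inequality yield
\begin{equation}\label{smooth}
|(S_\xi K)^2f|_\omega\lesssim\jx^{-\frac13}|f|_\omega .
\end{equation}

We split $K=K_<+K_>$, where $K_<:=\one_{|v|\le R_0}K$. We fix $R_0$ so large that $\nu^{-1}K_>$ has norm at most $1/2$ on $H$ and on $H_m$, and that $\int k^\sharp\omega\,du\le\nu\omega/2$ for $|v|>R_0$. By Minkowski's inequality, $SK$ is bounded and $SK_>$ has norm at most $1/2$ for each of the norms $\|\cdot\|_p$ and $\|\cdot\|_{p,w}$.

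\begin{lemma}\label{lem:weight}
Let $\xi\in\R^2$, $s\in H$ and $|s|_\omega<\infty$. If $f\in H_m$ solves $f=S_\xi(Kf+s)$, then $f\in H$ and $|f|_\omega\lesssim\|f\|_{H_m}+|s|_\omega$.
\end{lemma}

\begin{proof}
We have $f=\sum_{i\ge0}(S_\xi K_>)^iS_\xi(K_<f+s)$ in $H_m$. The function $K_<f$ has bounded support and is $O(\|f\|_{H_m})$ by \eqref{Kw}. Hence the series also converges in $H$ and for $|\cdot|_\omega$.
\end{proof}

\subsection{Estimates for the nonlinear collision operator}

A wedge of opening $\vartheta$ is a set $W\subset\R^3$ on which $\bar v/|\bar v|$ stays in an arc of length $\vartheta$. The whole space is a wedge of opening $2\pi$.

\begin{lemma}\label{lem:wedge}
Let $W$ be a wedge of opening $\vartheta\le2\pi$, and let $p,p'\ge0$ with $p+p'\le4/3$. Then
\[
Q^+(\one_Wz^pm,z^{p'}m)\lesssim\vartheta^{1-\frac34(p+p')}\jv m,\quad \nu[\one_Wz^pm]\lesssim\vartheta\jv .
\]
\end{lemma}

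\begin{proof}
The second estimate follows by cylindrical coordinates. For the first, let $\Lambda:=(\jv+|v_*|)/|v-v_*|\ge1$ and note that $\langle v'\rangle\le\jv+|v_*|$. If $v'\in W$, then $v'$ lies within $\vartheta|v'|$ of a fixed plane. Each component of $\sigma$ is uniformly distributed on $[-1,1]$, so
\begin{equation}\label{arch}
\int_{\mathbb S^2}\one_W(v')\,d\sigma\lesssim\vartheta\Lambda .
\end{equation}

The projection $\bar\sigma$ has density $2(1-|\bar\sigma|^2)^{-1/2}$ on the unit disc. A disc of radius $t$ meets each circle $|\bar\sigma|=r$ in length $O(t)$, and it meets them only for $r$ in an interval of length $2t$. Hence it has measure $O(t^{3/2})$. Since $4/3<3/2$, it follows that $\int|\bar\sigma-y|^{-4/3}d\sigma\lesssim1$ uniformly in $y\in\R^2$. Therefore
\[
\int_{\mathbb S^2}z(v')^{\frac43}\,d\sigma=\int_{\mathbb S^2}z(v_*')^{\frac43}\,d\sigma\lesssim\Lambda^{\frac43}.
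\]
By H\"older's inequality, $\int\one_W(v')z(v')^pz(v_*')^{p'}d\sigma\lesssim\vartheta^{1-\frac34(p+p')}\Lambda^{4/3}$. We conclude by $m(v')m(v_*')=m(v)m(v_*)$ and $\int m(v_*)|v-v_*|\Lambda^{4/3}dv_*\lesssim\jv$.
\end{proof}

\subsection{Some geometrical estimates outside a convex set}

Let
\[
a(x):=\frac{\eps}{\eps+|x|},\quad \Sigma_x:=\{v\mid(x,v)\in\Sigma\}.
\]
The set $\Sigma_x$ is a wedge of opening $O(a(x))$. For $x\in\Omega$, a line separates $x$ from $\cO$, so the complement of $\Sigma_x$ contains a half-space whose boundary passes through $v=0$. Now $F_0=M$ off $\Sigma$, while on $\Sigma$ the function $F_0$ is a convex combination of $M$ and $\cR M$. Hence there is $c_0>0$, depending only on $U$, such that
\[
\min\{\nu,\nu[F_0]\}\ge4c_0\jv .
\]
Reflection preserves $m$ and $z$, and $M_w\lesssim m$. Thus
\begin{equation}\label{R}
\cR(z^pm)\lesssim z^pm\quad(0\le p\le1).
\end{equation}
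On $\Sigma$ we have $\jv\tau\ge|x|-\eps$. Together with Lemma \ref{lem:wedge}, this gives
\begin{equation}\label{b}
|b|\lesssim\one_\Sigma\,e^{-c_0|x|}m,\quad |\nu[b]|\lesssim a\,e^{-c_0|x|}\jv,\quad |E|\lesssim a\,e^{-c_0|x|}\jv m .
\end{equation}

For a function $f\ge0$ of $x$, we define
\[
\cI f(x,v):=\jv\int_0^\infty e^{-c_0\jv s}f(x-s\bar v)\,ds .
\]

\begin{proposition}\label{prop:line}
For $0\le p\le2/3$, we have $\cI(|x|^{-p})\lesssim z^p$. In particular, $\cI a\lesssim\min\{1,\eps z\}^{1/2}$.
\end{proposition}

\begin{proof}
With $t=\jv s$, we have $|x-s\bar v|\ge|t-t_0|/z$ for some $t_0\in\R$, and $\int_0^\infty e^{-c_0t}|t-t_0|^{-p}dt\lesssim1$. For the last assertion, use $a\le\min\{1,\eps/|x|\}^{1/2}$.
\end{proof}

\section{Existence for the linearized case}\label{sec:lin}

From now on, $|U|\notin\{0,c_s\}$.

\subsection{The problem in the whole plane}

A computation of Gaussian moments shows that the functions $\chi_iM$ form an orthonormal basis of $\ker L$ and diagonalize $\mathsf A_\theta:=P(v\cdot\theta)P$. The eigenvalue is $U\cdot\theta$ for $i=1,2,3$, and it is $U\cdot\theta\pm c_s$ for $i=\pm$. Let $\Delta(\theta)$ be the least absolute value of these numbers, and let
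\[
\mu(\xi):=\min\left\{1,\ |\xi|+\Delta(\xi/|\xi|)\right\}.
\]

\begin{lemma}\label{lem:rect}
There are at most three pairwise nonparallel unit vectors $\ee_k$ such that, for $\eta>0$,
\[
\{|\xi|\le1,\ \mu\le\eta\}\subset\{|\xi|\le1,\ |\xi|\mu\le\eta^2\}\subset\bigcup_k\mathsf R_k,\quad \mathsf R_k:=\{|\xi|\le\eta,\ |\xi\cdot\ee_k|\le C\eta^2\}.
\]
In particular, these sets have measure $O(\eta^3)$. Hence $\mu^{-1}\in L^{3,\infty}$ and $(|\xi|\mu)^{-1}\in L^{3/2,\infty}$ on the unit disc.
\end{lemma}

\begin{proof}
Since $|U|\notin\{0,c_s\}$, all zeros of the eigenvalues, as functions on $\mathbb S^1$, are simple. They form at most three antipodal pairs. Let the $\ee_k$ be orthogonal to these pairs. Then $\mu(\xi)\gtrsim\min_k|\xi\cdot\ee_k|/|\xi|$. Also $\mu\ge|\xi|$ for $|\xi|\le1$. The inclusions follow.
\end{proof}

\begin{lemma}\label{lem:res}
For $\xi\ne0$ and $s\in H$, the equation $f=S_\xi(Kf+s)$ has a unique solution in $H$, and
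\[
\|f\|_H\lesssim\mu(\xi)^{-1}\left(\|s\|_H+|\xi|^{-1}\|Ps\|_H\right).
\]
\end{lemma}

\begin{proof}
Since $S_\xi K$ is compact, it suffices to prove the estimate. All norms below are those of $H$. Write $\xi=r\theta$, $f_0=Pf$, $f_1=f-f_0$ and $N=\|s\|+r^{-1}\|Ps\|$. We have $\jv f\in H$ and
\[
ir(v\cdot\theta)f-Lf_1=s.
\]
Pair this with $f$ and take real parts. We obtain $\|f_1\|^2\lesssim\|Ps\|\|f_0\|+\|s\|\|f_1\|$. Since $\|Ps\|\le\min\{1,r\}N\le\mu N$, it follows that
\begin{equation}\label{f1}
\|f_1\|\lesssim N+(\mu N\|f_0\|)^{\frac12}.
\end{equation}

Applying $P$ gives $ir\mathsf A_\theta f_0=Ps-irP((v\cdot\theta)f_1)$, so $\Delta(\theta)\|f_0\|\lesssim N+\|f_1\|$. Next, we pair the equation with $\varphi=(v\cdot\theta)f_0$. As $\ker L$ has finite dimension, $\|\varphi\|$ is comparable to $\|f_0\|$, and $\|\jv\varphi\|+\|L\varphi\|\lesssim\|f_0\|$. Thus $r\|f_0\|\lesssim(1+r)\|f_1\|+\|s\|$.

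These two estimates give $\mu\|f_0\|\lesssim N+\|f_1\|$. With \eqref{f1}, we get $\mu\|f_0\|+\|f_1\|\lesssim N$.
\end{proof}

We denote the Fourier transform in $x$ by a hat.

\begin{proposition}\label{prop:plane}
Suppose that either
\begin{itemize}
\item[(a)] $j\in Y$, and $N:=\|j\|_Y$; or
\item[(b)] $j=SA$ with $A$ microscopic, and $N:=\|A/\jv\|_Z<\infty$.
\end{itemize}
Then $g=SKg+j$ has a unique solution $g=:Gj$ in $X$, and $\|g\|_X\lesssim N$. Moreover, $g=g^\flat+g^\sharp$, where
\begin{equation}\label{dec}
\|g^\flat\|_2<\infty,\quad |\hat g^\sharp(\xi,v)|\le\one_{|\xi|\le1}\,\frac{C|\xi|^{-1}+\gamma_0(\xi)}{\mu(\xi)}\,\omega(v)
\end{equation}
for some constant $C$ and some $\gamma_0\in L^{3,\infty}$.
\end{proposition}

\begin{proof}
Let $g_1:=(I-SK_>)^{-1}j$ and $s:=K_<g_1$. Then $g_1$ is $O(N)$ in $Y$ in case (a), and in $Z$ in case (b). In both cases $\|g_1\|_2<\infty$. It remains to solve $g_2=SKg_2+Ss$ and to put $g=g_1+g_2$.

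Let $\gamma(\xi):=\|\hat g_1(\xi,\cdot)\|_{H_m}$. In case (a), $\|\gamma\|_{L^\infty}\lesssim N$. In case (b), $\|\hat g_1(\cdot,v)\|_{L^{3,\infty}}\lesssim N\omega(v)$. Minkowski's inequality for $\gamma^2$ in $L^{3/2,\infty}$ then gives $\|\gamma\|_{L^{3,\infty}}\lesssim N$. By \eqref{Kw},
\[
\|\hat s(\xi)\|_H+|\hat s(\xi)|_\omega\lesssim\gamma(\xi).
\]
In case (b), the equation for $g_1$ shows that $\hat s=L\hat g_1+\hat A-i(v\cdot\xi)\hat g_1$. The first two terms are microscopic, so $\|P\hat s\|_H\lesssim|\xi|\gamma$.

Let $f(\xi)$ solve $f=S_\xi(Kf+\hat s)$. It is measurable in $\xi$, since $S_\xi$ is norm continuous on $H$. By Lemmas \ref{lem:res} and \ref{lem:weight}, $|f(\xi)|_\omega\lesssim\mathsf w\gamma$, where
\[
\mathsf w:=\mu^{-1}(1+|\xi|^{-1})\ \text{ in case (a)},\qquad \mathsf w:=\mu^{-1}\ \text{ in case (b)}.
\]
We define $\hat g_3:=(S_\xi K)^{18}f$. By \eqref{smooth},
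\[
|\hat g_3(\xi,v)|\lesssim\jx^{-3}\mathsf w(\xi)\gamma(\xi)\,\omega(v).
\]
On $|\xi|\le1$, the function $\mathsf w\gamma$ is $O(N)$ in $L^{3/2,\infty}$ by Lemma \ref{lem:rect}. On $|\xi|>1$, the function $\jx^{-3}\mathsf w\gamma$ is $O(N)$ in $L^1\cap L^2$. Hence $\|g_3\|_X\lesssim N$. Also $g_3=SKg_3+(SK)^{18}Ss$. Therefore
\begin{equation}\label{gform}
g:=g_1+\sum_{i=0}^{17}(SK)^iSs+g_3
\end{equation}
solves the equation, and $\|g\|_X\lesssim N$. Taking $\hat g^\sharp=\one_{|\xi|\le1}\hat g_3$, we obtain \eqref{dec}.

For uniqueness, let $g\in X$ satisfy $g=SKg$. Take $\varphi\in C_c^\infty(\R^2)$ equal to $1$ near the origin, and put $g^\rho:=\varphi(x/\rho)g$ for $\rho\ge1$. Then $g^\rho=SKg^\rho+j^\rho$, where $j^\rho:=S(\rho^{-1}v\cdot(\nabla\varphi)(x/\rho)\,g)\in Y$. We have
\[
\|j^\rho\|_\infty\lesssim\rho^{-1}\|g\|_X,\quad \|j^\rho\|_{\frac43}\lesssim\rho^{-1}\rho^{2(\frac34-\frac13)}\|g\|_X=\rho^{-\frac16}\|g\|_X .
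\]
We apply the construction above to $j^\rho$. For a.e.\ $\xi$, the function $\hat g^\rho-\hat g_1$ belongs to $H_m$ and solves the equation for $f$. By Lemmas \ref{lem:weight} and \ref{lem:res}, it equals $f$. Hence $g^\rho$ is given by \eqref{gform}. The Hausdorff--Young and Minkowski inequalities give $\|\gamma\|_{L^4}\lesssim\rho^{-1/6}\|g\|_X$, while $\jx^{-3}\mathsf w\in L^{4/3}$. Thus $\|g^\rho\|_\infty\lesssim\rho^{-1/6}\|g\|_X$. Letting $\rho\to\infty$, we get $g=0$.
\end{proof}

\subsection{The problem outside the cylinder}

Let $\tilde\nu(x,v)\ge2c_0\jv$. We denote by $S_\Omega^{\tilde\nu}$ the operator $S_\Omega$ with $\nu[F_0]$ replaced by $\tilde\nu$. By convexity, $\tau=\infty$ on $\Gamma^+$. Integration along lines therefore gives, for $x\in\Omega$,
\begin{equation}\label{SO}
S^{\tilde\nu}_\Omega A=\tilde A+\one_\Sigma\,\cE(\tau)\,(\cR\tilde A)(q,v),\quad \tilde A(x,v):=\int_0^\tau\cE(s)A(x-s\bar v,v)\,ds,
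\end{equation}
where $\cE(s):=\exp(-\int_0^s\tilde\nu(x-t\bar v,v)\,dt)$. In particular, $S_\Omega^{\tilde\nu}$ preserves positivity.

\begin{lemma}\label{lem:S}
Let $p,p'\ge0$, $p+p'\le2/3$ and $c\in\{0,c_0\}$. If $|A|\le|x|^{-p}e^{-c|x|}\jv z^{p'}m$, then
\[
|S_\Omega^{\tilde\nu}A|+|SA|\lesssim e^{-c|x|}z^{p+p'}m .
\]
\end{lemma}

\begin{proof}
We have $\cE(s)e^{-c|x-s\bar v|}\le e^{-c|x|}e^{-c_0\jv s}$. Hence Proposition \ref{prop:line} bounds $\tilde A$, including its trace on $\Gamma^+$. It bounds $SA$ in the same way. For the boundary term, use \eqref{R} and $\cE(\tau)\lesssim e^{-c_0|x|}$.
\end{proof}

\begin{lemma}\label{lem:diff}
Let $\Theta:=e^{-c_0|x|}(\one_\Sigma+\min\{1,\eps z\}^{1/2})$. If $|A|\le\jv\omega$, then $|(S_\Omega-S)A|\lesssim\Theta\omega$.
\end{lemma}

\begin{proof}
For $x\in\cO$, this follows from $|SA|\lesssim\omega$. Let $x\in\Omega$. The boundary term in \eqref{SO} and the part $s>\tau$ of $SA$ are $O(\one_\Sigma e^{-c_0|x|}\omega)$. Since $\nu[F_0]-\nu=\nu[b]$, we have
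\[
|\cE(s)-e^{-\nu s}|\le e^{-4c_0\jv s}\int_0^s|\nu[b]|(x-t\bar v,v)\,dt .
\]
By \eqref{b} and Fubini's theorem, the remaining part is $O(\omega\,e^{-c_0|x|}\cI a)$. We conclude by Proposition \ref{prop:line}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:D}]
Let $\|\phi\|_\infty\le1$. We write
\[
\cD\phi=(S_\Omega-S)K\phi+2S_\Omega Q^+(b,\phi)-S_\Omega(b\,\nu[\phi]).
\]
The first term is $O(\Theta\omega)$ by Lemma \ref{lem:diff}. Lemma \ref{lem:wedge} gives $|Q^+(b,\phi)|\lesssim a^{1/2}e^{-c_0|x|}\jv m$, and $a^{1/2}\le\eps^{1/2}|x|^{-1/2}$. By Lemma \ref{lem:S}, the second term is $O(\eps^{1/2}e^{-c_0|x|}\omega)$, hence $O(\Theta\omega)$. The third term is $O(e^{-c_0|x|}\omega)$. It vanishes off $\Sigma$, because $b$ vanishes along the whole backward ray from such a point. Therefore $\psi:=\cD\phi$ satisfies
\[
|\psi|\lesssim\Theta\omega\le e^{-c_0|x|}\left(\one_\Sigma\,\omega+\eps^{\frac12}z^{\frac76}m\right).
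\]
In particular, $\|\psi\|_Y\lesssim1$.

Since $M$ and $F_0$ are $O(m)$, Lemma \ref{lem:wedge} now gives
\[
|K\psi|+|K_0\psi|\lesssim Q^+(|\psi|,m)+m\,\nu[|\psi|]\lesssim\eps^{\frac12}\left(|x|^{-\frac12}+1\right)e^{-c_0|x|}\jv m .
\]
By Lemma \ref{lem:S}, both $SK\psi$ and $S_\Omega K_0\psi$ are $O(\eps^{1/2}e^{-c_0|x|}\omega)$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lin}]
Let $j:=S_\Omega A_1+(S_\Omega-S)A_2$. By Lemma \ref{lem:diff}, $\|j\|_Y\lesssim\|S_\Omega A_1\|_Y+\|A_2/\jv\|_\infty$. The equation reads $\phi=SK\phi+\cD\phi+j+SA_2$. By Proposition \ref{prop:plane}, it is equivalent in $X$ to
\begin{equation}\label{GD}
\phi=G\cD\phi+Gj+GSA_2 .
\end{equation}
Uniqueness in that proposition also gives $G\cD=\cD+GSK\cD$. Hence
\[
(G\cD)^2=\cD^2+\cD\,(GSK\cD)+(GSK\cD)\,G\cD,
\]
and this operator has norm $O(\eps^{1/2})$ on $X$ by Lemma \ref{lem:D}. For small $\eps$, the Picard series $\sum_i(G\cD)^i$ converges and has norm $O(1)$. It inverts $I-G\cD$, which proves the lemma.
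\end{proof}

\section{Existence for the nonlinear case}\label{sec:nonlin}

\begin{proof}[Proof of Lemma \ref{lem:bil}]
We take the norm in $x$ under the collision integrals and use the product estimate in $L^{3,\infty}$ or in $L^\infty$. The two bounds then reduce to $Q^+(\omega,\omega)+\omega\,\nu[\omega]\lesssim\jv\omega$, which follows from Lemma \ref{lem:wedge}. The last assertion is the conservation of mass, momentum and energy.
\end{proof}

We now prove Theorem \ref{thm:exist} in three steps.

\emph{Existence and uniqueness.} By \eqref{b}, the bound $a\le(\eps/|x|)^{2/3}$ and Lemma \ref{lem:S}, we have $\|S_\Omega E\|_Y\lesssim\eps^{2/3}$. For $\psi\in X$, let $\Phi(\psi)$ be the solution given by Lemma \ref{lem:lin} with $A_1=E$ and $A_2=Q(\psi,\psi)$. By Lemma \ref{lem:bil}, for some $C\ge1$ independent of $\eps$,
\begin{gather*}
\|\Phi(\psi)\|_X\le C\eps^{\frac23}+C\|\psi\|_X^2,\\
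\|\Phi(\psi)-\Phi(\psi')\|_X\le C(\|\psi\|_X+\|\psi'\|_X)\|\psi-\psi'\|_X.
\end{gather*}
Let $\delta=1/(4C)$ and $2C\eps^{2/3}\le\delta$. Then $\Phi$ is a contraction on the closed ball of radius $\delta$. Its fixed point $\phi$ is the only solution of \eqref{IE} in this ball, and $\|\phi\|_X\le2C\eps^{2/3}$.

\emph{Positivity.} Let $F=F_0+\phi$. For small $\eps$ we have $\nu[F]\ge2c_0\jv$, and $F=S_\Omega^{\nu[F]}Q^+(F,F)$. Hence the negative part of $F$ satisfies
\begin{equation}\label{neg}
F_-\le2S_\Omega^{\nu[F]}Q^+(F_-,F_+),\quad F_+\le M+|b|+|\phi| .
\end{equation}
Let $N:=\|F_-\|_\infty$ and $R\ge1$. Off $\Sigma$ we have $F\ge M-2C\eps^{2/3}\omega$. If $\eps$ is small in terms of $R$, this is positive where $|v|\le R$ and $z\le R$. Therefore
\[
F_-\le N\omega\left(\one_\Sigma+R^{-\frac23}z^{\frac23}+R^{-\frac13}\jv^{\frac13}\right).
\]
We use this bound in $Q^+(F_-,M)$, and the bound $F_-\le N\omega$ in the other two terms. By Lemma \ref{lem:wedge} and \eqref{Kw},
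\[
Q^+(F_-,F_+)\lesssim N\left(a^{\frac12}+R^{-\frac13}+\eps^{\frac23}\right)\jv m .
\]
Now \eqref{neg} and Lemma \ref{lem:S} give $N\lesssim(\eps^{1/2}+R^{-1/3})N$. Taking $R$ large and then $\eps$ small, we get $N=0$. Finally, $Q^+(F,F)\lesssim\jv m$, so $F\lesssim m$ by Lemma \ref{lem:S}.

\emph{The limit at infinity.} Let $h:=F-M$ and $\rho(x):=\|h(x,\cdot)\|_{H_m}$. Then $|h|\lesssim m$, and $\rho\in L^4\cap L^\infty$ by Minkowski's inequality. We have
\[
v\cdot\nabla_xh+\nu[F]h=Kh+Q^+(h,h).
\]
The right hand side is $O(\jv m)$. It is also $O(\rho)$, because the kernel of $Q^+(\cdot,m)$, like $k^+$, is $O(|u-v|^{-1})$. Hence it is $O(\rho^{1/4}\jv m^{3/4})$. Integrating along lines, we obtain
\begin{equation}\label{hdec}
|h|\lesssim m^{\frac34}\left(e^{-c_0|x|}+\cI(\rho^{\frac14})\right),\qquad \rho^2\lesssim e^{-2c_0|x|}+\int m^{\frac12}\,\cI(\rho^{\frac12})\,dv .
\end{equation}
The last integral is the convolution of $\rho^{1/2}\in L^8\cap L^\infty$ with a function in $L^1(\R^2)$, so it tends to zero at infinity. Thus $\rho\to0$. Since $|\bar v|\le\jv$, the first estimate in \eqref{hdec} shows that $h\to0$ uniformly in $v$. This completes the proof of Theorem \ref{thm:exist}.

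\section{The logarithmic correction to the drag}\label{sec:drag}

We first show that the term with a single collision approximates $\phi$ to order $\eps$.

\begin{lemma}\label{lem:first}
Let $\phi_1:=S_\Omega E$. Then $\|\phi-\phi_1\|_X\lesssim\eps$.
\end{lemma}

\begin{proof}
Let $\hat v=\bar v/|\bar v|$, and let $d=|x\times\hat v|$ be the distance from the origin to the line through $x$ with direction $\hat v$. For some $t_0$, we have $a(x-t\hat v)\le\eps(\eps+d)^{-1/8}|t-t_0|^{-7/8}$. By \eqref{b}, in the notation of \eqref{SO},
\[
|\tilde E|\lesssim e^{-c_0|x|}zm\int_0^\infty e^{-c_0t}a(x-t\hat v)\,dt\lesssim\eps(\eps+d)^{-\frac18}e^{-c_0|x|}zm .
\]
In particular, $|\tilde E|\lesssim\eps^{7/8}zm$ on $\Gamma^+$. Since $d\le\eps$ on $\Sigma$, it follows from \eqref{R} that $|\phi_1|\lesssim\eps d^{-1/8}e^{-c_0|x|}zm$.

The velocities with $2^{-i-1}<d/|x|\le2^{-i}$ lie in two wedges of opening $O(2^{-i})$. Lemma \ref{lem:wedge} with $p=1$ and $p'=0$ gives
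\[
|K_0\phi_1|\lesssim\eps|x|^{-\frac18}e^{-c_0|x|}\jv m\sum_{i\ge0}2^{\frac i8-\frac i4}.
\]
Hence $\|S_\Omega K_0\phi_1\|_Y\lesssim\eps$ by Lemma \ref{lem:S}. We apply Lemma \ref{lem:lin} to $\phi-\phi_1$, with $A_1=K_0\phi_1$ and $A_2=Q(\phi,\phi)$. Since $\|\phi\|_X^2\lesssim\eps^{4/3}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:drag}]
We have $F_0=M$ on $\Gamma^+$, $|\Psi|\lesssim\jv$, and $\partial\cO$ has length $O(\eps)$. Lemma \ref{lem:first} gives
\[
\bD-\bD_0=\int_{\Gamma^+}\Psi\phi_1\,n\cdot v\,dvd\ell+O(\eps^2).
\]
We insert \eqref{SO} and use the change of variables $y=x-s\bar v$, for which $dy=(n\cdot v)\,d\ell ds$. The integral becomes
\[
\int_\Omega I(y)\,dy,\quad I(y):=\int_{-\Sigma_y}\Psi(x,v)\,\cE\,E(y,v)\,dv .
\]
Here $x$ is the point at which the ray from $y$ with velocity $v$ hits $\cO$, and $\cE\le1$ is the attenuation between $y$ and $x$. By \eqref{b}, $|I|\lesssim a^2e^{-c_0|y|}$. Hence the regions $|y|\le10\eps$ and $|y|\ge1$ contribute $O(\eps^2)$.

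Let $10\eps<|y|<1$. For $v\in-\Sigma_y$ we have $b(y,v)=0$, so $E=Kb+Q^+(b,b)$. We exchange the velocities before and after the collision and use \eqref{arch} to get
\[
\int_{-\Sigma_y}\jv\,Q^+(|b|,|b|)\,dv\lesssim a\iint|b(y,u)||b(y,u_*)|\,(\langle u\rangle+|u_*|)^2\,dudu_*\lesssim a^3 .
\]
Since $\int a^3dy\lesssim\eps^2$, only $Kb$ remains.

We parametrize $u\in\Sigma_y$ and $v\in-\Sigma_y$ by points $q,x\in\partial\cO$:
\[
u=(r\ee,u_3),\quad v=(-r'\ee',v_3),\quad \ee=\frac{y-q}{|y-q|},\quad \ee'=\frac{y-x}{|y-x|}.
\]
By convexity, $q$ is visible from $y$ when $n(q)\cdot\ee<0$, and the angular measure is $(n(q)\cdot\ee)_-|y-q|^{-1}d\ell(q)$. The same holds for $x$. Let $B:=\cR M-M$. Its explicit formula is smooth in $u\in\R^3$, and $|B|+\langle u\rangle|\nabla_uB|\lesssim m$. We define
\[
J(q,x,\ee,\ee'):=(n(q)\cdot\ee)_-(n(x)\cdot\ee')_-\int\Psi(x,v)k(v,u)B(q,u)\,rr'\,drdr'du_3dv_3 .
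\]
If $\ee\cdot\ee'\ge0$, then $|u-v|^2\ge r^2+r'^2+(u_3-v_3)^2$. In particular, the derivatives of $k$ with respect to $\ee$ and $\ee'$ are bounded by $|u-v||\nabla k|$. By Lemma \ref{lem:k}, $J$ is therefore bounded and Lipschitz in $(\ee,\ee')$ on this set, uniformly in $q$ and $x$.

The attenuation factors $\cE$ and $e^{-\nu(u)\tau(y,u)}$ differ from $1$ by $O(|y|z(v))$ and $O(|y|z(u))$ respectively. The singularities of $z(u)$ and $z(v)$ are cancelled by $rr'$. Moreover, $\ee$ and $\ee'$ differ from $\hat y:=y/|y|$ by at most $2\eps/|y|$. Consequently, the contribution of $Kb$ to $I(y)$ is
\[
\frac1{|y|^2}\iint J(q,x,\hat y,\hat y)\,d\ell(q)d\ell(x)+O\left(\frac{\eps^2}{|y|^2}\left(\frac\eps{|y|}+|y|\right)\right).
\]
Integrating over $10\eps<|y|<1$, we obtain $\bD_1\log(1/(10\eps))+O(\eps^2)$. Since $\bD_1=O(\eps^2)$, the expansion follows. The assertion on the sign is Proposition \ref{prop:sign}.
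\end{proof}

\section{The wake and the Mach waves}\label{sec:far}

Let $h:=F-M=b+\phi$. For a function $f$ of $x$, we write $f_\lambda(t,y):=\lambda f(\lambda^2t\ee+\lambda y\theta)$. This scaling preserves the norm of $L^{3,\infty}$, and $\|f_\lambda\|_{L^2}=\lambda^{-1/2}\|f\|_{L^2}$. The following compactness allows us to pass to the limit in the nonlinear term.

\begin{lemma}\label{lem:cpt}
For a.e.\ $v$ and every sequence $\lambda_i\to\infty$, the sequence $h_{\lambda_i}(\cdot,v)$ is relatively compact in $L^2_{\rm loc}(\R^2)$.
\end{lemma}

\begin{proof}
By \eqref{GD} and $b\in Y$, the function $h$ has a decomposition \eqref{dec}. Fix $v$; the constants in this proof may depend on $v$ and $h$. We have $h^\flat_\lambda\to0$ in $L^2$. Fix $\Lambda\ge1$, and let $\eta:=\Lambda/\lambda<1$.

We decompose the unit disc dyadically according to the size of $|\xi|\mu$ or of $\mu$. By Lemma \ref{lem:rect},
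\[
\int_{|\xi|\mu>\eta^2}\frac{d\xi}{(|\xi|\mu)^2}\lesssim\frac1\eta,\qquad \int_{\mu>\eta}\frac{\gamma_0^2}{\mu^2}\,d\xi\lesssim\frac1\eta .
\]
For the second estimate, note that $\gamma_0^2$ has integral $O(t)$ over a set of measure $O(t^3)$. Hence the part of $h^\sharp$ with frequencies $|\xi|\mu>\eta^2$ is $O(\Lambda^{-1/2})$ in $L^2$ after rescaling. The rest is a sum of functions $p_k$, where $\hat p_k$ is supported in $\mathsf R_k$ and is $O(1)$ in $L^{3/2,\infty}$. Thus
\[
\|\hat p_k\|_{L^1}\lesssim\eta,\quad \|\hat p_k\|_{L^{4/3}}\lesssim\eta^{\frac14}.
\]

If $\ee_k=\pm\ee$, then $(p_k)_\lambda$ is $O(\Lambda^3)$ in $C^1(\R^2)$. Otherwise, every line parallel to $\theta$ meets $\mathsf R_k$ in length $O(\eta^2)$. The Fourier transform of $t\mapsto p_k(t\ee+y\theta)$ is bounded by the integral of $|\hat p_k|$ over these lines. By H\"older's inequality, its norm in $L^{4/3}(\R)$ is $O(\eta^{1/2}\eta^{1/4})$. The Hausdorff--Young inequality then gives
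\[
\sup_y\|(p_k)_\lambda(\cdot,y)\|_{L^4(\R)}\lesssim\lambda^{\frac12}\eta^{\frac34}=\Lambda^{\frac34}\lambda^{-\frac14}\to0 .
\]
Since $\Lambda$ is arbitrary, the sequence is totally bounded in $L^2$ on every bounded set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:far}]
In the whole plane, $v\cdot\nabla_xh=Lh+Q(h,h)+\mathfrak s$, where $\mathfrak s:=-(n\cdot v)h\,d\ell$ is a measure on $\partial\cO$. Hence
\begin{equation}\label{resc}
\lambda^{-2}(v\cdot\ee)\partial_th_\lambda+\lambda^{-1}(v\cdot\theta)\partial_yh_\lambda=Lh_\lambda+\lambda^{-1}Q(h_\lambda,h_\lambda)+\lambda^{-2}\mathfrak s^\lambda ,
\end{equation}
where $\mathfrak s^\lambda$ is the image of $\mathfrak s$ in the variables $(t,y)$. Since $\int n\,d\ell=0$, we have $\int\chi_i\mathfrak s^\lambda dv\to\mathfrak m_i\delta_{(0,0)}$. It suffices to identify the limit along a subsequence of an arbitrary sequence $\lambda\to\infty$. We may thus assume that $h_\lambda\to h_\infty$ weakly in $L^2_{\rm loc}(\R^2;H_m)$.

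\emph{Strong convergence.} For $\varphi\in C_c^\infty(\R^2)$, let $\bar h_\lambda(v):=\iint\varphi h_\lambda\,dtdy$. By \eqref{resc} and Lemma \ref{lem:bil}, $L\bar h_\lambda\to0$ pointwise. By \eqref{Kw} and the weak convergence, $K\bar h_\lambda\to K\bar h_\infty$ pointwise. Hence $\bar h_\lambda\to\nu^{-1}K\bar h_\infty$ pointwise, and this limit must equal $\bar h_\infty$. Therefore $Lh_\infty=0$. Using a countable dense set of $\varphi$ and Lemma \ref{lem:cpt}, we see that $h_\lambda(\cdot,v)\to h_\infty(\cdot,v)$ in $L^2_{\rm loc}$ for a.e.\ $v$.

By dominated convergence, $h_\lambda\to h_\infty$ in $L^2_{\rm loc}(\R^2;H_m)$. Likewise, $Q(h_\lambda,h_\lambda)\to Q(h_\infty,h_\infty)$ in $L^1_{\rm loc}$ for a.e.\ $v$, with local norms bounded by a multiple of $\jv\omega$. Since $b_\lambda\to0$, we also have $\|h_\infty\|_{3,w}\le\|\phi\|_{3,w}\lesssim\eps^{2/3}$.

\emph{The form of the limit.} By Lemma \ref{lem:weight} with $\xi=0$, $h_\infty(t,y,\cdot)$ belongs to $H$, and hence to $\ker L$. We multiply \eqref{resc} by $\lambda\chi_i$, integrate in $v$, and pass to the limit. This gives $\partial_y\mathsf A_\theta h_\infty=0$. A function in $L^{3,\infty}(\R^2)$ that does not depend on $y$ vanishes, so $\mathsf A_\theta h_\infty=0$. This proves (1). In the other cases, $h_\infty=\sum_iw_i\chi_iM$, where $i$ ranges over $\{1,2,3\}$ in case (2) and over $\{+\}$ in case (3).

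\emph{The limit equations.} Lemma \ref{lem:weight} holds for every exponent in $(0,1)$ in place of $\beta$. Applied with $1-\beta/4$, it gives $|\zeta_i|\lesssim z^{2/3}m^{-1/2}$, so $\zeta_i\jv\omega$ is integrable. By the symmetry of $L$ and Fubini's theorem,
\[
\int(v\cdot\theta)\chi_ih_\lambda\,dv=\int\zeta_iLh_\lambda\,dv .
\]
We multiply \eqref{resc} by $\lambda^2\chi_i$ and integrate in $v$. In the flux term, we use the last identity and substitute $Lh_\lambda$ from \eqref{resc}. In the sense of distributions, we obtain
\begin{multline*}
\partial_t\int(v\cdot\ee)\chi_ih_\lambda\,dv+\partial_y^2\int\zeta_i(v\cdot\theta)h_\lambda\,dv-\partial_y\int\zeta_iQ(h_\lambda,h_\lambda)\,dv\\
=\int\chi_i\mathfrak s^\lambda\,dv+O(\lambda^{-1}).
\end{multline*}
Let $\lambda\to\infty$. For a collision invariant $\chi$, we have $Q(\chi M,\chi M)=-\frac12L(\chi^2M)$; this follows by differentiating $Q(e^{s\chi}M,e^{s\chi}M)=0$ twice at $s=0$. Hence
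\[
-\int\zeta_iQ(h_\infty,h_\infty)\,dv=\frac12\int(v\cdot\theta)\chi_i\Big(\sum_jw_j\chi_j\Big)^2M\,dv .
\]

In case (2), this integral vanishes because the integrand is odd in $c\cdot\theta$. In case (3), Gaussian moments give $\int(c\cdot\theta)\chi_+^3M\,dv=5/2$ and $c_s\int\chi_+^3M\,dv=11/6$, so the right hand side is $w_+^2/3$. In both cases, $\int(v\cdot\ee)\chi_i\chi_jM\,dv=(U\cdot\ee)\delta_{ij}$. By parity in $c\cdot\ee$ and in $c_3$, we also have $\int\zeta_i(v\cdot\theta)\chi_jM\,dv=-\kappa_i\delta_{ij}$. Therefore $w_+$ solves \eqref{Burgers} in case (3), while in case (2),
\[
|U|\partial_tw_i-\kappa_i\partial_y^2w_i=\mathfrak m_i\delta_{(0,0)} .
\]

\emph{Identification.} A solution of the homogeneous heat equation in $L^{3,\infty}(\R^2)$ has its Fourier transform supported at the origin. It is thus a polynomial, and so it is zero. Since $\cG_i\in L^{3,\infty}$, this proves (2).

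In case (3), the function $w$ in \eqref{HC} solves \eqref{Burgers} by the Hopf--Cole transformation. As $|\mathfrak m_+|\lesssim\eps$, we have $|w|\lesssim\eps\cG_+$. By the Liouville property just proved,
\[
w_+-w=-\frac1{3U\cdot\ee}\,\partial_y\cG_+*\big((w_++w)(w_+-w)\big).
\]
Since $\partial_y\cG_+\in L^{3/2,\infty}(\R^2)$, we get $\|w_+-w\|_{L^{3,\infty}}\lesssim\eps^{2/3}\|w_+-w\|_{L^{3,\infty}}$. Hence $w_+=w$ for small $\eps$. This completes the proof.
\end{proof}

\appendix

\section{The sign of $\bD_1$ for a circular cylinder}

In this section, the implied constants do not depend on $U$.

\begin{proposition}\label{prop:sign}
Let $\cO$ be a disc, $\alpha=1$, and let $T$ be constant. Then $\bD_1\cdot U<0$ for all large $|U|$.
\end{proposition}

\begin{proof}
By homogeneity and rotation, we may take the unit disc and $U=(V,0)$. Write $\ee=-(\cos\varphi,\sin\varphi)$. The flux of $M$ onto the wall is $V(n_1)_++O(1)$. Hence, for $u\in\Pi_\ee$ and with $c_T:=\pi\sqrt{\pi T}/4$,
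\[
\bar\Psi(v)=(2|\bar v|+c_T)\bar v,\quad \bar B(u)=|\bar u|\left(N(\varphi)M_w(u)-2M(u)\right),
\]
where
\[
N(\varphi)=VN_0(\varphi)+O(1),\quad N_0(\varphi):=\int_0^{2\pi}(\cos s)_+(\cos(s-\varphi))_+\,ds .
\]
By the Cauchy--Schwarz inequality, $N_0(\varphi)<N_0(0)$ for $0<|\varphi|\le\pi$. Let $I^\pm(u):=\int_{\Pi_{-\ee}}\bar\Psi_1(v)k^\pm(v,u)\,dv$, so that the first component of $\bD_1$ is $\int_{\mathbb S^1}\int_{\Pi_\ee}(I^+-I^-)\bar B\,dud\ee$.

We use polar coordinates $v=u+\rho\eta$, where $\eta=(-\ee\cos\psi,\sin\psi)$ and $|\psi|<\pi/2$. Then $|\bar v|=\rho\cos\psi-|\bar u|$ and
\[
I^+(u)=\frac4{\sqrt\pi}\iint_{\rho\cos\psi>|\bar u|}(2|\bar v|+c_T)|\bar v|\cos\varphi\ e^{-(\rho+u\cdot\eta-V\cos\varphi\cos\psi)^2}\,d\rho d\psi .
\]
Thus $|I^+|\lesssim V^2+\langle u\rangle^2$. For fixed $u$, as $V\to\infty$,
\[
V^{-2}I^+(u)\to8(\cos\varphi)_+^3\int_{-\pi/2}^{\pi/2}\cos^4\psi\,d\psi=3\pi(\cos\varphi)_+^3 .
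\]

The term $-2M(u)$ in $\bar B$ contributes $O(V^2)$ through $I^+$. Its contribution through $I^-$ is exponentially small, since $u_1\le0$ or $v_1\le0$ there. Let $c_w:=\int_{\Pi_\ee}|\bar u|M_w\,du>0$. By dominated convergence, the term $NM_w$ contributes through $I^+$ the amount
\[
3\pi c_wV^3\int(\cos\varphi)_+^3N_0(\varphi)\,d\varphi+o(V^3).
\]
For $I^-$, we use $dvd\ee=|\bar v|^{-1}d^3v$ and the concentration of $M$ near $U$. The contribution is $-4\pi c_wN_0(0)V^3+o(V^3)$. Since $3\pi\int(\cos\varphi)_+^3d\varphi=4\pi$, we conclude that
\[
\lim_{V\to\infty}\frac{\bD_1\cdot U}{V^4}=3\pi c_w\int_{-\pi/2}^{\pi/2}\cos^3\varphi\,\left(N_0(\varphi)-N_0(0)\right)d\varphi<0 .\qedhere
\]
\end{proof}

\end{document}
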